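\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}

\title{Distributed Collective Tree Exploration with Optimal Regret}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In distributed collective tree exploration, $k$ agents leave the root of an unknown tree and can exchange information only through whiteboards placed at the nodes. We present a deterministic algorithm that, for every activation order, visits all $n$ nodes of a tree of depth $D$ and brings the agents back to the root within
\[
2n+O\!\left(k\log^2(k)D\right)
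\]
moves. The best previous bound was $2n+O(k2^kD)$. Up to a constant factor, the new overhead cannot be improved even with unrestricted communication, which disproves a conjectured exponential gap between the two models. For synchronous agents with whiteboards, the competitive ratio drops from $O(k/\log k)$, known since 2004, to $O(\log^2 k)$. The proof shows that the multiscale power regularizer of Cosson and Massouli\'e tolerates arbitrarily outdated information.
\end{abstract}

\section{Introduction}

Suppose that $k$ agents must visit every node of an unknown tree, and that an agent can inform the others only by leaving a note where it stands. It may then walk into a branch that has already been explored, or stay in a crowded branch while help is needed elsewhere. News travels only when someone carries it, and carrying it costs moves. \textit{How much does the team lose by having no central coordinator?}

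\textit{Distributed asynchronous collective tree exploration} (DACTE), defined by Cosson and Massouli\'e \cite{CM25}, makes the question precise. The agents start at the root and know $k$, but nothing about the tree. Every node has an initially blank whiteboard. An adversary repeatedly activates one agent, which sees the edges at its node, reads and writes the whiteboard there, and crosses one edge. The agent has no access to the next whiteboard until it is activated again. A node is visited once an agent has been activated at it. Memory and computation are free. An algorithm has \textit{regret} $r(k)$ if it needs at most $2n+O(r(k)\,kD)$ moves on trees with $n$ nodes and depth $D$, and \textit{competitive ratio} $c(k)$ if it needs at most $c(k)(n+kD)$ moves.

The best known regret for DACTE is $O(2^k)$ and the best known competitive ratio is $O(k/\log k)$ \cite{CM25,CT26}. With unrestricted communication, both are $\Theta(\log^2k)$ \cite{CM25,CM26}. It was conjectured in \cite{CM25} that the distributed and centralized models are exponentially far apart.

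\paragraph{Main result.}
We show that whiteboards suffice to attain the centralized optimum.

\begin{theorem}[Distributed asynchronous exploration]\label{thm:async}
For every $k\ge2$, there is a deterministic DACTE algorithm that makes at most
\[
2n+O\!\left(k\log^2(k)D\right)
\]
moves on any tree with $n$ nodes and depth $D$, whatever the activation order. An agent halts only at the root, and only after all nodes have been visited.
\end{theorem}

Every deterministic asynchronous algorithm has competitive ratio, and hence regret, $\Omega(\log^2k)$, even with unrestricted communication \cite{CM25}. The optimal regret and the optimal competitive ratio of DACTE are therefore both $\Theta(\log^2 k)$, and the conjectured gap does not exist.

Whiteboard communication was first studied in the \textit{synchronous} model of Fraigniaud, G\k{a}sieniec, Kowalski and Pelc \cite{FGKP06}. There, every agent acts once per round, agents at the same node use its whiteboard in turn, and an offline team needs $\Theta(n/k+D)$ rounds.

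\begin{theorem}[Distributed synchronous exploration]\label{thm:sync}
In the synchronous whiteboard model, the same algorithm visits all nodes and returns all agents to the root within
\[
\frac{2n}{k}+O\!\left(\log^2(k)D\right)
\]
rounds. In particular, its competitive ratio is $O(\log^2k)$.
\end{theorem}

\paragraph{Technical challenges.}
Our starting point is the centralized algorithm of Cosson and Massouli\'e \cite{CM26}. It rounds the fractional allocation that minimizes $\sum_u y_u^{1+\eps}$, where $y_u$ is the mass below $u$ and $\eps=\Theta(1/\log k)$. We take from that paper the regularizer, the idea of charging movement to the growth of its minimum, the fact that leaves are at comparable distances from a common ancestor, and the treatment of a deletion as an infinite elongation. The regularizer suits local computation because it is homogeneous: a subtree is summarized by one effective length, whatever mass it receives.

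Two obstacles remain. First, there is no common allocation to round, since each node computes its own from what it has heard. The electrical argument of \cite{CM26} concerns a single network, whereas the edges of one path may now use different ones. We replace it with an inequality for the quantity $\sigma_u+\log y_u$, where $\sigma_u$ measures how strongly $y_u$ reacts to the effective length below $u$. This quantity increases towards the root, and it also increases with news from outside the subtree of $u$. It can therefore be telescoped across nodes that disagree (Lemma~\ref{lem:elongation}).

Second, the rounding of \cite{CM26} moves an agent from one leaf to another in a single step. A distributed agent must decide again at every node, and tiny corrections could make it oscillate along a long path. We control this with \textit{deadlines}, which tell a subtree how deep it may become before it must release each agent. Only branching nodes revise deadlines, and only after a substantial change.

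\paragraph{Related works.}
The $O(k/\log k)$-competitive algorithm of \cite{FGKP06} works with whiteboards, and its analysis is tight \cite{HKLT14}. To our knowledge, no better ratio was known in that model. Other distributed guarantees have an overhead superlinear in $D$ \cite{BCGX11,CMV23}, or need a team that grows with the tree \cite{DDKPU15}. The first overhead linear in $D$ was obtained in \cite{CM25}, by reduction to deterministic layered graph traversal of width $k$. Coester and Tudose \cite{CT26} showed that the latter has competitive ratio $\Theta(2^k)$, which gives $2n+O(k2^kD)$ moves and leaves no room for a better traversal algorithm in that reduction.

With unrestricted communication, the tree-mining approach led successively to the ratios $k/\exp(\Omega(\sqrt{\log k}))$ \cite{Cos24}, $O(\sqrt k)$ \cite{CM24} and $O(\log^2k)$ \cite{CM26}. Like those algorithms, ours always takes an untouched edge when one is available, and regards a subtree with a single agent as a leaf. Hysteresis is used for online rounding in \cite{CM24b,CM26}. Our deadlines resemble the bounds passed down in recursive best-first search \cite{Kor93}, and our ordering of concurrent events is in the spirit of \cite{Lam78,HW90}. The proofs of Theorems~\ref{thm:async} and~\ref{thm:sync} do not use any external result.

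\section{Notations and preliminaries}

\subsection{Notations}
The tree $T$ has root $r$ and depth $D\ge1$. We write $|u|$ for the depth of $u$, $d(\cdot,\cdot)$ for the distance, and $T_u$ for the subtree rooted at $u$. The relation $u\preceq v$ means $u\in T_v$, and $u\prec v$ adds $u\neq v$. The path $u\to v$ contains $u$ but not $v$. \textit{Edge $u$} joins $u$ to its parent. Nodes are named by their port sequences from the root, which agents can track. The function $\log$ is the natural logarithm. We set
\[
q=1+\lceil\log_2k\rceil,\qquad \eps=1/q,\qquad p=1+\eps,
\]
so that $q\ge2$, $k\le2^q$ and $1+\log k\le q$.

It is convenient to attribute actions to nodes. An agent that leaves $v$ carries a message \textit{sent} by $v$. The neighbor \textit{receives} it at the agent's next activation. Messages can thus be delayed arbitrarily and can overtake each other. An \textit{execution} is a finite sequence of activations.

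\subsection{Views and the power regularizer}
During an execution, each node $v$ writes at most one \textit{record} $(v,C_v)$, where $C_v$ is a set of children of $v$. The record announces that the subtrees of all other children are fully explored. We name a record by its author, and call a set $A$ of records a \textit{view}. Given $A$, define from the bottom up
\begin{equation}\label{eq:length}
L_u=\begin{cases}
0&\text{if }u\notin A,\\
\left(\sum_{c\in C_u}\ell_c^{-q}\right)^{-\eps}&\text{if }u\in A,
\end{cases}
\qquad \ell_u=1+L_u,\qquad \lambda_u=|u|+L_u,
\end{equation}
with $0^{-\eps}=\infty$ and $\infty^{-q}=0$. We call $\ell_u$ the \textit{effective length} and $\lambda_u$ the \textit{effective depth} of $u$. Both depend only on $A\cap T_u$ and are nondecreasing in $A$. The node $u$ is \textit{closed} if $\ell_u=\infty$, and \textit{open} otherwise.

The root is \textit{listed} in every view. If $v\in A$ is listed, so are the members of $C_v$. The open listed nodes form a tree $T(A)$, which is empty if $r$ is closed. Its leaves are exactly its nodes without a record in $A$, and we call them \textit{tips}. We spread a mass $k$ over $T(A)$ by
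\begin{equation}\label{eq:mass}
y_r=k,\qquad y_c=\pi_c\,y_v,\qquad\text{where }\pi_c=(L_v/\ell_c)^q\text{ for }c\in C_v.
\end{equation}
The fractions $\pi_c$ at a node sum to one.

\begin{lemma}[Geometry of the allocation]\label{lem:geometry}
If $\xi\preceq v$ is a tip of $T(A)$, then
\[
L_v\le d(v,\xi),\qquad
y_v^\eps L_v=\sum_{u\in\xi\to v}y_u^\eps,\qquad
\frac{\partial \ell_v}{\partial\ell_\xi}=\left(\frac{y_\xi}{y_v}\right)^p.
\]
In the last identity, $\ell_\xi$ is treated as a free variable in $[1,\infty)$.
\end{lemma}
\begin{proof}
For an open $c\in C_v$, equations \eqref{eq:length} and \eqref{eq:mass} give $L_v\le\ell_c$, $y_v^\eps L_v=y_c^\eps+y_c^\eps L_c$ and $\partial\ell_v/\partial\ell_c=(L_v/\ell_c)^{q+1}=\pi_c^p$. Iterate along the path to $\xi$.
\end{proof}

For $v=r$, the middle identity is the optimality condition for the regularizer $\sum_{u\ne r}y_u^p$ of \cite{CM26}. So \eqref{eq:mass} is its minimizer on $T(A)$. Our potential is the minimum value,
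\begin{equation}\label{eq:phi}
\Phi(A)=k^pL_r,\qquad\text{which satisfies }\Phi(A)\le2kD\text{ whenever $r$ is open.}
\end{equation}

\subsection{Supply curves}
Let $u$ be listed in $A$. For real $\lambda\ge|u|$, override the effective depth of $u$ by $\lambda$, so that $\ell_u=\lambda-|u|+1$, and recompute \eqref{eq:length} and \eqref{eq:mass} at its ancestors. The resulting mass $y_u$ is denoted by $F_u^A(\lambda)$. This \textit{supply curve} depends only on $A\setminus T_u$. By convention, $F_u^A(\infty)=0$. The \textit{elasticity} of the curve is
\[
\sigma_u=-\eps\,\frac{\partial\log y_u}{\partial\log\ell_u},\qquad\text{and we put}\qquad\tau_u=1-\frac{L_u}{\ell_u}\,\sigma_u .
\]
At the root, $\sigma_r=0$. If $v$ is the parent of $u$, then $y_u=y_vL_v^q\,\ell_u^{-q}$. Since
\begin{equation}\label{eq:chain}
\frac{\partial\log(y_vL_v^q)}{\partial\log L_v}=q\tau_v
\qquad\text{and}\qquad
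\frac{\partial\log L_v}{\partial\log\ell_u}=\pi_u,
\end{equation}
we obtain the recursion
\begin{equation}\label{eq:sigma}
1-\sigma_u=\pi_u\tau_v .
\end{equation}
By induction, $\sigma_u,\tau_u\in[0,1]$. Hence $y_u$ is nonincreasing in $\ell_u$, and $y_u\ell_u^q$ is nondecreasing.

Two cases will matter. If $C_v$ has an open member other than $u$, then $\pi_u<1$, and $F_u^A$ decreases strictly and continuously to $0$. Otherwise $\pi_u=1$ and $\lambda_v=\lambda_u$, so $F_u^A=F_v^A$ on $[|u|,\infty)$.

\begin{lemma}[Comparing two views]\label{lem:compare}
Let $u$ be listed in $A$ and let $A\subseteq B$. At every finite $\lambda\ge|u|$,
\[
0\le\sigma_u^A-\sigma_u^B\le\log\frac{F_u^B}{F_u^A}.
\]
In particular, both $F_u$ and $\sigma_u+\log F_u$ are nondecreasing in the view.
\end{lemma}
\begin{proof}
The view enters only through the numbers $\gamma_v=\sum_{c\in C_v,\,c\not\succeq u}\ell_c^{-q}$ for $v\succ u$. They are no larger in $B$ than in $A$. We treat them as nonnegative real parameters.

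First fix these parameters. We claim that for each $v\succeq u$, as a function of $L_v$,
\begin{equation}\label{eq:tau}
\tau_v\text{ is nonincreasing}\qquad\text{and}\qquad L_v^q\tau_v\text{ is nondecreasing.}
\end{equation}
This holds at the root, where $\tau_r=1$. Assume it at $v\succ u$, and let $c$ be the child of $v$ towards $u$. As $\ell_c$ grows, $L_v$ grows and $\pi_c=1/(1+\gamma_v\ell_c^q)$ does not. By \eqref{eq:sigma}, $\sigma_c$ is then nondecreasing, so $\tau_c$ is nonincreasing. Moreover,
\[
L_c^q\tau_c=\frac{L_c^q}{\ell_c}+\left(\frac{L_c}{\ell_c}\right)^{q+1}\ell_c^q(1-\sigma_c)
=\frac{L_c^q}{1+L_c}+\left(\frac{L_c}{1+L_c}\right)^{q+1}L_v^q\tau_v
\]
is nondecreasing. This proves \eqref{eq:tau}.

Now fix $\ell_u$ and decrease one parameter $\gamma_v$ continuously. With $c$ as above, $L_v$ increases and $\ell_c$ stays fixed. By \eqref{eq:chain}, $\mathrm d\log y_c=q\tau_v\,\mathrm d\log L_v$. Applying \eqref{eq:tau} to $1-\sigma_c=L_v^q\tau_v/\ell_c^q$ gives
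\[
0\le-\mathrm d\sigma_c\le q\pi_c\tau_v\,\mathrm d\log L_v\le\mathrm d\log y_c .
\]
All lengths and fractions below $c$ are unchanged. Thus $\mathrm d\log y_u=\mathrm d\log y_c$, and by \eqref{eq:sigma}, $\mathrm d\sigma_u$ equals $\mathrm d\sigma_c$ times a factor in $[0,1]$. So $0\le-\mathrm d\sigma_u\le\mathrm d\log y_u$. Integrate this, changing the parameters one at a time.
\end{proof}

\section{Algorithm and analysis}

\subsection{Algorithm description}
A \textit{deadline vector} is a vector $\mu=(\mu(1),\dots,\mu(k+1))$ with entries in $[0,\infty]$ and $\mu(1)=\infty$. It grants a subtree of effective depth $\lambda$ the \textit{quota}
\[
Z_\mu(\lambda)=\#\{h:\mu(h)>\lambda\}.
\]
In particular, $Z_\mu(\infty)=0$. The whiteboard of $v$ holds:
\begin{itemize}[itemsep=0pt]
\item a view $A_v$, initially empty, consisting of the records that $v$ \textit{knows};
\item the numbers of messages sent and received on each incident edge;
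\item a deadline vector $\mu_v$ obtained from the parent, where $\mu_r=(\infty,\dots,\infty)$ at all times;
\item a deadline vector $\nu_c$ for each child $c$, initially $(\infty,|c|,\dots,|c|)$.
\end{itemize}
Messages are numbered $1,2,\dots$ on each edge and in each direction. A message from $v$ contains its number and the current $A_v$. A message to a child $c$ also contains the current $\nu_c$.

\paragraph{Agent's strategy.}
An agent activated at $v$ first delivers its message, if it has one. It updates the counters and adds the records of the message to $A_v$. If this is the highest-numbered message received from the parent so far, its vector becomes $\mu_v$. For each child $c$, let $x_c$ be the number of messages that $v$ has sent to $c$ minus the number it has received from $c$. The \textit{load} is $x=1+\sum_cx_c$. The agent then applies the following rules in order until it moves or halts, evaluating everything in the current view $A_v$. Ties are broken by port number.

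\medskip
\textbf{a) Explore.} If some child has never been sent an agent, move to such a child.

\textbf{b) Record.} If $v$ has no record, let $C$ be its set of open children. If $C=\emptyset$ or $x\le Z_{\mu_v}(|v|)$, add the record $(v,C)$ to $A_v$.

\textbf{c) Ascend.} If $x>Z_{\mu_v}(\lambda_v)$, move to the parent, or halt if $v=r$.

\textbf{d) Descend.} If exactly one child $c$ is open, \textit{copy} $\mu_v$ into $\nu_c$. Otherwise \textit{refresh} $\nu_c$ for each open child $c$: with $G=F_c^{A_v}$, and for $h=2,\dots,k+1$,
\[
\text{if }G(\nu_c(h))\ge h-\tfrac54,\quad\text{increase $\nu_c(h)$ until }G(\nu_c(h))=h-\tfrac32 .
\]
In both cases, move to an open child $c$ with $x_c<Z_{\nu_c}(\lambda_c)$.

\medskip
We call a message sent by rule d) \textit{regular}. These are the downward messages with number at least $2$. The load counts distinct agents, so $x\le k$. At $v\ne r$, it equals the number of messages received from the parent minus the number sent to the parent. Because views only grow and records travel along edges, we also have two facts about knowledge.
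\begin{enumerate}[label=(K\arabic*),itemsep=0pt]
\item If $v$ knows the record $\xi$, so does every node on the path between $\xi$ and $v$.
\item What a node knows about the other side of an incident edge is exactly what the highest-numbered message received on that edge says about that side. It is nothing if there is no such message.
\end{enumerate}

\begin{lemma}\label{lem:defined}
The algorithm is well defined and has the following properties.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item When $v$ writes a record with $C_v\ne\emptyset$, it is the root or has received a regular message, it has received nothing from the members of $C_v$, and $x\ge|C_v|+1$.
\item If a regular message to $u$ carries the view $B$ and the vector $\mu$, then $u$ is listed in $B$ and
\begin{equation}\label{eq:Q}\tag{Q}
F_u^B(\lambda)+\tfrac14<Z_\mu(\lambda)\le F_u^B(\lambda)+\tfrac32\qquad\text{for all finite }\lambda\ge|u|.
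\end{equation}
Inequality \eqref{eq:Q} also holds for $u=r$ and $\mu=\mu_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
A node without a record never reaches rule d): if b) writes nothing, then $\lambda_v=|v|$ and c) applies. Next, suppose that $u\ne r$ gets past rule a) before receiving any regular message. We show by induction on the height of $T_u$ that it writes an empty record and sends the agent up. Its load is $1$, so every child has answered the single message it was sent. By induction each answer contained an empty record of that child. Hence $C=\emptyset$, and $u$ becomes closed.

This proves the first assertion of (i). It also shows that when any node writes its record, each child has been sent exactly one message, and the children that answered are closed. The rest of (i) follows.

At the root, \eqref{eq:Q} holds because $F_r=k$ and $Z_{\mu_r}=k+1$. We prove (ii) by induction on time. A node $v$ that reaches d) has a record and is open, so $C_v\neq\emptyset$. By (i), (K2) and the induction hypothesis, $v$ is listed in $A_v$, and $\mu_v$ satisfies \eqref{eq:Q} with the curve $F_v^{A_v}$. The open children lie in $C_v$, so they are listed too. If only one child $c$ is open, then $F_c^{A_v}=F_v^{A_v}$ on $[|c|,\infty)$ and the copy inherits \eqref{eq:Q}.

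If several children are open, then $v$ has never copied, since closed nodes stay closed. The curves $G$ used in successive refreshes of $\nu_c$ are nondecreasing in time by Lemma~\ref{lem:compare}. After each refresh we therefore have, for $h\ge2$,
\begin{equation}\label{eq:band}
G(\nu_c(h))<h-\tfrac54,\qquad\text{and}\qquad G(\nu_c(h))\ge h-\tfrac32\ \text{ if }\nu_c(h)>|c|.
\end{equation}
Let $\lambda\ge|c|$ be finite and let $h\ge1$ be an integer. If $\nu_c(h)>\lambda$, then $h\le G(\lambda)+3/2$. If $h\le G(\lambda)+5/4$, then $h\le k+1$ and $\nu_c(h)>\lambda$. These two implications give \eqref{eq:Q}.

It remains to find the child required by d). The quotas of the open children sum to at least $Z_{\mu_v}(\lambda_v)$. This is clear after a copy. After a refresh, the sum is an integer larger than $y_v+1/2\ge Z_{\mu_v}(\lambda_v)-1$. As c) did not apply, the sum is at least $x>\sum_cx_c$, so some open child is below its quota.
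\end{proof}

\subsection{Proof strategy for bounding the number of moves}\label{sec:phases}
Fix an execution. Its \textit{skeleton} $S$ is the set of nodes listed in the view that contains all records written. By Lemma~\ref{lem:defined}, regular messages go only to nodes of $S$. Lengths, masses and curves at nodes of $S$ depend only on records of nodes of $S$. When comparing views below, we ignore all other records.

For $u\ne r$, let $U_u$ be the number of upward messages on edge $u$, and let $X_u$ be the number of agents in $T_u$ at the end. The number of moves is
\begin{equation}\label{eq:moves}
\sum_{u\ne r}(2U_u+X_u),\qquad\text{where}\quad\sum_{u\ne r}X_u\le kD.
\end{equation}
If $u\notin S$, then $U_u\le1$. We bound the other terms by following a chain of messages that alternate in direction. Let $a(i)$ be the value of $\lambda_u$ in the view carried by upward message $i$ on edge $u$, and set $a(0)=|u|$.

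\begin{lemma}[One round trip]\label{lem:trip}
Let $2\le i\le U_u$. Let $j$ be the highest number that $u$ had received from its parent when it sent upward message $i$. Let $i'$ be the highest number that the parent had received from $u$ when it sent downward message $j$, or $0$ if there was none. Then $i'<i$, message $j$ is regular, and its vector $\mu$ satisfies
\[
i-i'\le Z_\mu(a(i'))-Z_\mu(a(i)).
\]
\end{lemma}
\begin{proof}
The order of the events gives $i'<i$. When $u$ sent message $i$, its load was at most $j-i+1$. Thus $j\ge i\ge2$, and rule c) gives $Z_\mu(a(i))\le j-i$. When the parent sent message $j$, its counter satisfied $x_u\ge j-1-i'$, and its value of $\lambda_u$ was $a(i')$ by (K2). Rule d) gives $Z_\mu(a(i'))\ge j-i'$.
\end{proof}

Start from $i=U_u$, and replace $i$ by $i'$ as long as $i\ge2$. This produces numbers $i_0<i_1<\dots<i_R=U_u$ with $i_0\le1$, where $R=R_u\ge0$. We call the step from $i_{t-1}$ to $i_t$ the $t$-th \textit{phase} of edge $u$, and write $a_t=a(i_t)$. Let $Z_t$ and $F_t$ be the quota function and the supply curve of $u$ given by the downward message of this phase.

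Lemma~\ref{lem:trip} implies $a_0<a_1<\dots<a_R\le\infty$. The downward message of phase $t+1$ was sent after upward message $i_t$, hence after the downward message of phase $t$. So $F_t\le F_{t+1}$. Define
\[
\delta_t=F_t(a_{t-1})-F_t(a_t),\qquad V_u=\sum_{t=1}^{R_u}\delta_t .
\]
Thus $V_u$ is the fractional mass that leaves $T_u$, measured with the curve of each phase. By \eqref{eq:Q}, $F_t\le Z_t\le F_t+3/2$, and this also holds at $\infty$. Summing Lemma~\ref{lem:trip} gives, for every $u\neq r$,
\begin{equation}\label{eq:U}
U_u\le1+V_u+\tfrac32R_u .
\end{equation}

The first proposition below bounds the rounding loss and is proved in Appendix~\ref{sec:rounding}. The second bounds the fractional movement and occupies the rest of this section.

\begin{proposition}\label{prop:rounding}
Every execution satisfies $\sum_uR_u\le20\sum_uV_u+12kD+55q|S|$.
\end{proposition}

\begin{proposition}\label{prop:fractional}
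Every execution satisfies
\[
|S|\le1+16qkD\qquad\text{and}\qquad\sum_uV_u\le800q^2kD+64q|S|+kD.
\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:async} and~\ref{thm:sync}]
By \eqref{eq:moves}, \eqref{eq:U} and the two propositions, every execution has at most
\[
2(n-1)+kD+2\sum_uV_u+3\sum_uR_u\le 2n+O(q^2kD)
\]
moves. Each activation results in a move or a halt. An agent halts only if $r$ is closed in $A_r$, since the quota of the root is otherwise $k+1$.

If $v$ is closed in $A_r$, then so are all its children. For members of $C_v$ this follows from \eqref{eq:length}. The others were closed in $A_v$ when the record was written, and that view travels with the record. So at the first halt, every node is closed in $A_r$. In particular it has written a record and has been visited. This proves Theorem~\ref{thm:async}.

A synchronous round is equivalent to activating the agents once each in a fixed order, because an agent uses only the whiteboard of the node it leaves. Every round before the first halt has $k$ moves, so that halt occurs within $2n/k+O(q^2D)$ rounds. By (K1), every node is then closed in its own view. From then on all agents ascend, and they halt within $D+1$ more rounds.
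\end{proof}

\subsection{A sequential history}
We first arrange the records of $S$ in a single sequence. It is generally not the order in which they were written.

\begin{lemma}[Ordering the records]\label{lem:order}
There is a total order $<$ on the records of $S$ with the following property. If at some moment a node $v$ knows $\xi'$ but does not know $\xi$, and $\xi\in T_v$, then $\xi'<\xi$.
\end{lemma}
\begin{proof}
Let each $w\in S$ keep a list of the records of $T_w\cap S$ in the order in which it learns them. Records that arrive together from a child are appended in the order of that child's list. After the execution, complete the lists by fictitious messages from each node to its parent, from the bottom up.

A message from a child $c$ conveys a prefix of the list of $c$. So the final list of its parent, restricted to $T_c$, is the final list of $c$. Define $<$ by the final list of the root. By induction, its restriction to $T_w$ is the final list of $w$. Hence the records of $T_w$ known to $w$ always form an initial segment of that restriction.

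Given $v,\xi,\xi'$, let $w$ be the lowest common ancestor of $v$ and $\xi'$. By (K1), at the given moment $w$ knows $\xi'$ and does not know $\xi$. Both lie in $T_w$, so $\xi'<\xi$.
\end{proof}

Write $A_{<\xi}$ and $A_{\le\xi}$ for the initial segments of this order. Apply the lemma at $v$ just before it writes its record: everything that $v$ then knows lies in $A_{<v}$. Apply it just afterwards, using Lemma~\ref{lem:defined}(i): the record of $v$ precedes those of the members of $C_v$. Consequently, $\xi$ is a tip of $T(A_{<\xi})$, and adding its record raises $\ell_\xi$ from $1$ to
\[
s_\xi=1+|C_\xi|^{-\eps}\in(1,\infty].
\]
We call $\xi$ a \textit{fork} if $C_\xi\ne\emptyset$, even when $|C_\xi|=1$, and a \textit{deletion} otherwise.

A view is \textit{admissible} if it is an initial segment of the order, or the view of some node at some moment. In either case, if it contains the record of $v$, it contains everything that $v$ knew when writing that record.

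\begin{lemma}[Tips are balanced]\label{lem:balance}
A fork $v$ has mass $y_v\ge|C_v|/2$ in $A_{<v}$. In an admissible view $A$, every node of $T(A)$ has mass at least $4^{-q}$, and any two tips $\xi,\xi'\prec w$ satisfy $d(w,\xi)\le8\,d(w,\xi')$.
\end{lemma}
\begin{proof}
Let $m=|C_v|\geq 1$, and let $B$ be the view of $v$ just before it writes its record. Rule b) and Lemma~\ref{lem:defined} give $m+1\le F_v^B(|v|)+3/2$, so $F_v^B(|v|)\ge m/2$. Since $B\subseteq A_{<v}$, the first claim follows from Lemma~\ref{lem:compare}.

In $B\cup\{v\}$, all members of $C_v$ are tips and $\ell_v\le2$. As $y_v\ell_v^q$ is nondecreasing in $\ell_v$, each of them has mass at least $2^{-q-1}\ge4^{-q}$. If $c\in C_v$ is a tip of an admissible view $A$, then $A\supseteq B\cup\{v\}$, so $y_c=F_c^A(|c|)\ge4^{-q}$. The root has mass $k$, and every other node of $T(A)$ has at least the mass of a tip below it.

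Thus $1/4\le y_u^\eps\le2$ throughout $T(A)$. Lemma~\ref{lem:geometry} now gives $d(w,\xi)/4\le y_w^\eps L_w\le2d(w,\xi')$.
\end{proof}

\subsection{Elongations: telescoping across outdated views}
The next lemma bounds the movement caused by lengthening a tip, when each edge above the tip uses its own view. Let
\[
\psi(y)=y\left(1+\log\frac ky\right),
\]
which is increasing on $(0,k]$.

\begin{lemma}[Elongation with outdated views]\label{lem:elongation}
Let $\xi$ be a tip of $T(A)$, and let $P$ be a set of nodes of the path $\xi\to r$. For each $u\in P$, let $B_u\subseteq A\setminus T_u$ be a view in which $u$ is listed. Assume that
\begin{equation}\label{eq:nested}
B_u\setminus T_v\subseteq B_v\qquad\text{for all }u\prec v\text{ in }P.
\end{equation}
Let $\lambda_u(s)$ and $y_u(s)$ be computed in $A$ with $\ell_\xi$ overridden by $s\in[1,\infty)$. Then
\[
\boxed{\;-\sum_{u\in P}\frac{\mathrm d}{\mathrm ds}F_u^{B_u}(\lambda_u(s))\le q\,\psi(y_\xi(s)).\;}
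\]
\end{lemma}
\begin{proof}
Fix $s$. Let $\hat y_u$ and $\hat\sigma_u$ be the value and the elasticity of $F_u^{B_u}$ at $\lambda_u(s)$. Lemma~\ref{lem:compare} gives $\hat y_u\le y_u$. By Lemma~\ref{lem:geometry},
\begin{equation}\label{eq:rate}
-\frac{\mathrm d}{\mathrm ds}F_u^{B_u}(\lambda_u(s))
=q\,\frac{\hat\sigma_u}{\ell_u}\,\hat y_u\left(\frac{y_\xi}{y_u}\right)^p
\le q\,\frac{\hat\sigma_u}{\ell_u}\,\min\{y_\xi,\hat y_u\}.
\end{equation}
Put $\hat g_u=\hat\sigma_u+\log\hat y_u$ and $J_u=[\hat g_u-\hat\sigma_u/\ell_u,\ \hat g_u]$. We claim that these intervals lie in $(-\infty,\log k]$ and have disjoint interiors.

Within any single view, write $g_u=\sigma_u+\log y_u$. For a child $c$ of $v$, \eqref{eq:sigma} gives
\[
\sigma_c=(1-\tau_v)+(1-\pi_c)\tau_v\le\sigma_v-\frac{\sigma_v}{\ell_v}-\log\pi_c,
\]
that is,
\begin{equation}\label{eq:g}
g_c\le g_v-\frac{\sigma_v}{\ell_v}.
\end{equation}
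Using this in $A$, together with Lemma~\ref{lem:compare}, we get $\hat g_u\le g_u^A\le g_r^A=\log k$.

Now let $u\prec v$ be in $P$, and consider the view $B=B_v\cup(A\cap T_v)$, again with $\ell_\xi=s$. It contains $B_u$ by \eqref{eq:nested}. It has the same lengths as $A$ inside $T_v$, and the same supply curve as $B_v$ at $v$. Lemma~\ref{lem:compare} and \eqref{eq:g} therefore give
\[
\hat g_u\le g_u^B\le g_v^B-\frac{\sigma_v^B}{\ell_v}=\hat g_v-\frac{\hat\sigma_v}{\ell_v},
\]
which proves the claim.

Since $\ell_u\ge1$, we have $e^g\ge\hat y_u$ for all $g\in J_u$. The sum of \eqref{eq:rate} over $P$ is thus at most
\[
q\sum_{u\in P}\int_{J_u}\min\{y_\xi,e^g\}\,\mathrm dg
\le q\int_{-\infty}^{\log k}\min\{y_\xi,e^g\}\,\mathrm dg=q\,\psi(y_\xi).\qedhere
\]
\end{proof}

We now apply this to the sequential history. The root is open in every $A_{<\xi}$, so only the last record can close it. Let $\mathcal E$ be the set of records of $S$, excluding the one that closes the root if there is one. For $\xi\in\mathcal E$, let $y_\xi(s)$ be the mass of $\xi$ in $A_{<\xi}$ when $\ell_\xi=s$.

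\begin{lemma}[Charging phases to records]\label{lem:charge}
We have
\[
\sum_uV_u\le kD+q\sum_{\xi\in\mathcal E}\int_1^{s_\xi}\psi(y_\xi(s))\,\mathrm ds .
\]
\end{lemma}
\begin{proof}
Say that a record $\xi\in T_u$ \textit{belongs} to phase $t$ of edge $u$ if it appears in upward message $i_t$ but not in upward message $i_{t-1}$. Here message $0$ is empty. A record belongs to at most one phase of each edge. By Lemma~\ref{lem:order}, the records of $T_u$ in each of these messages form an initial segment of the order restricted to $T_u$. Hence
\begin{equation}\label{eq:split}
\delta_t=\sum_{\xi\text{ belongs to phase }t}\Big[F_t\big(\lambda_u(A_{<\xi})\big)-F_t\big(\lambda_u(A_{\le\xi})\big)\Big].
\end{equation}
A record that closes the root contributes at most $k$ on each of at most $D$ edges.

Fix $\xi\in\mathcal E$, and let $P$ be the set of edges that have a phase to which $\xi$ belongs. For $u\in P$, let $B_u$ be the part outside $T_u$ of the view in the downward message of that phase. When the parent of $u$ sent this message, it did not know $\xi$, by (K2) and the definition of $i_{t-1}$. Lemma~\ref{lem:order} gives $B_u\subseteq A_{<\xi}$.

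To check \eqref{eq:nested}, let $v\succ u$ be in $P$. By (K1), at that same moment $v$ knew $B_u\setminus T_v$ and did not know $\xi$. The upward message that ends the relevant phase of edge $v$ contains $\xi$, so it was sent later. At that later time, the knowledge of $v$ outside $T_v$ was exactly $B_v$, by (K2). Thus $B_u\setminus T_v\subseteq B_v$.

Integrate Lemma~\ref{lem:elongation}, with $A=A_{<\xi}$, over $s\in[1,s_\xi)$. The left-hand side becomes the total contribution of $\xi$ to \eqref{eq:split}, provided that $F_u^{B_u}(\lambda_u(s))$ tends to $F_u^{B_u}(\lambda_u(A_{\le\xi}))$. If $u$ stays open, this holds by continuity. If $\xi$ closes $u$, let $c\succeq u$ be the highest node that it closes. Since the root stays open, $c$ has a sibling in $T(A_{<\xi})$. Then $F_u^{B_u}(\lambda_u(s))\le y_u(s)\le y_c(s)\to0$, as required.
\end{proof}

\subsection{Forks, deletions and the end of the proof of Proposition~\ref{prop:fractional}}
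For $\xi\in\mathcal E$, let $\Delta_\xi=\Phi(A_{\le\xi})-\Phi(A_{<\xi})$. Lemma~\ref{lem:geometry} and \eqref{eq:phi} give
\begin{equation}\label{eq:energy}
\Delta_\xi=\int_1^{s_\xi}y_\xi(s)^p\,\mathrm ds,\qquad\sum_{\xi\in\mathcal E}\Delta_\xi\le2kD.
\end{equation}
The choice of $\eps$ makes $\psi(y)$ comparable to $q\,y^p$ over a wide range of masses. For $64^{-q}\le y\le k$,
\begin{equation}\label{eq:psi}
\psi(y)\le64\,y^p\,(1+\log k+q\log64)\le400q\,y^p .
\end{equation}

\paragraph{Forks.}
Let $m=|C_\xi|\ge1$. Since $m\le k$, we have $3/2\le s_\xi\le2$. Lemma~\ref{lem:balance} and $\sigma_\xi\le1$ give $y_\xi(s)\ge(m/2)s^{-q}$. Thus \eqref{eq:psi} applies on all of $[1,s_\xi]$, and
\begin{equation}\label{eq:fork}
\int_1^{s_\xi}\psi(y_\xi(s))\,\mathrm ds\le400q\,\Delta_\xi .
\end{equation}
The same lower bound on the mass gives
\begin{equation}\label{eq:size}
\Delta_\xi\ge\left(\frac m2\right)^p\int_1^{3/2}s^{-q-1}\,\mathrm ds\ge\frac m4\cdot\frac{1-(2/3)^q}{q}\ge\frac m{8q}.
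\end{equation}

\paragraph{Deletions.}
Let $\xi\in\mathcal E$ be a deletion. Let $w$ be its lowest ancestor with at least two children in $T(A_{<\xi})$, which exists because the root stays open. Let $c$ be the child of $w$ towards $\xi$, let $c'$ be another child in that tree, and put $b=b_\xi=d(w,\xi)$.

During the elongation, $\ell_c=b-1+s$ and $y_\xi=y_c$. Lemmas~\ref{lem:geometry} and~\ref{lem:balance} give $\ell_{c'}\le8b$ and $y_c(1)\ge4^{-q}$. Using $\sigma_c\le1$ for the lower bound and $L_w\le\ell_{c'}$ for the upper bound, we get
\[
\left(\frac{b}{4\ell_c}\right)^q\le y_\xi(s)\le k\left(\frac{\ell_{c'}}{\ell_c}\right)^q\le\left(\frac{16b}{\ell_c}\right)^q.
\]
While $\ell_c\le16b$, inequality \eqref{eq:psi} applies. On the remaining range, substitute $z=\ell_c/(16b)$. The integral of $\psi(y_\xi(s))$ over that range is at most
\[
16b\int_1^\infty z^{-q}\,(q+q\log z)\,\mathrm dz=16b\left(\frac q{q-1}+\frac q{(q-1)^2}\right)\le64b.
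\]
Therefore
\begin{equation}\label{eq:deletion}
\int_1^{\infty}\psi(y_\xi(s))\,\mathrm ds\le400q\,\Delta_\xi+64\,b_\xi .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:fractional}]
Every node of $S\setminus\{r\}$ belongs to $C_\xi$ for exactly one fork $\xi$. So \eqref{eq:size} and \eqref{eq:energy} give $|S|-1\le16qkD$. A deletion $\xi\in\mathcal E$ closes $b_\xi$ nodes of $S$, and each node closes at most once in the sequential history. Hence $\sum_\xi b_\xi\le|S|$. Substituting \eqref{eq:fork} and \eqref{eq:deletion} into Lemma~\ref{lem:charge}, and using \eqref{eq:energy}, gives the bound on $\sum_uV_u$.
\end{proof}

\section*{Conclusion}
Asynchronous agents that communicate only through whiteboards can explore a tree with regret and competitive ratio $\Theta(\log^2k)$, the same order as a centrally controlled team. For synchronous agents we obtain the ratio $O(\log^2k)$. We do not claim that this is optimal: the lower bound of \cite{DLS07} for that model is $\Omega(\log k/\log\log k)$. Our algorithm copies entire views, as the model permits. We leave open whether the same regret is possible when each agent carries only polylogarithmically many bits.

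\paragraph{AI disclosure.}
The results and the text of this paper were produced by an AI model. The proofs have not been refereed or formally verified.

\appendix
\section{Proof of Proposition~\ref{prop:rounding}}\label{sec:rounding}

We show that two consecutive phases nearly always involve a constant amount of fractional movement, and we charge the exceptions to the skeleton. The first step is that the gap between two supply curves varies slowly.

\begin{lemma}\label{lem:slow}
Let $c$ be listed in $A$, let $A\subseteq B$, and put $\Gamma=F_c^B-F_c^A$. Define the \emph{$c$-cell} of a finite $\lambda\ge|c|$ as the integer $\lfloor q\log_2(\lambda-|c|+1)\rfloor$. If $\lambda$ and $\lambda'$ have the same $c$-cell, then $\Gamma(\lambda')\le2\Gamma(\lambda)$.
\end{lemma}
\begin{proof}
With $\ell=\lambda-|c|+1$, the definition of elasticity gives
\[
-\frac{\ell}{q}\,\Gamma'=\sigma_c^BF_c^B-\sigma_c^AF_c^A=\sigma_c^B\,\Gamma-F_c^A\,(\sigma_c^A-\sigma_c^B).
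\]
By Lemma~\ref{lem:compare} and $\log z\le z-1$, this is a difference of two numbers in $[0,\Gamma]$. So $|\Gamma'|\le q\Gamma/\ell$. Hence $\Gamma\ell^q$ is nondecreasing and $\Gamma\ell^{-q}$ is nonincreasing. Within a cell, $\ell^q$ varies by a factor less than $2$.
\end{proof}

Fix an edge $u$ with $R=R_u\ge1$, and use the notation of Section~\ref{sec:phases}. For $1\le t<R$, put $\rho_t=F_{t+1}(a_t)-F_t(a_t)\ge0$. Telescoping gives
\begin{equation}\label{eq:rise}
\sum_{t<R}\rho_t=V_u+F_R(a_R)-F_1(a_0)\le V_u+X_u .
\end{equation}
For the inequality, let $x$ be the load of $u$ when it sent its last upward message. Then $F_R(a_R)\le Z_R(a_R)\le x-1\le X_u$.

\paragraph{Sources.}
For $1\le t<R$, the vector of phase $t$ has an entry in $(a_{t-1},a_t]$, by Lemma~\ref{lem:trip}. This entry is finite, so the vector is not a copy of $\mu_r$. Tracing it back through copies, we reach a refresh of $\nu_c$ for some edge $c\succeq u$. We call $c$ the \textit{source} of phase $t$.

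Apply (K2) at each copying node. The downward message of phase $t$ then agrees outside $T_c$ with the view used in that refresh. Also, $F_t$ agrees on $[|u|,\infty)$ with the curve $G$ of that refresh.

Once a node has copied, it never refreshes again, and it always copies to the same child. Successive copies come from messages with nondecreasing numbers. It follows that:
\begin{itemize}[itemsep=0pt]
\item as $t$ grows, the source stays fixed or moves towards the root;
\item phases with the same source come from refreshes in weakly chronological order;
\item for each $c$, at most one edge at each depth has a phase with source $c$.
\end{itemize}

\begin{lemma}[Hysteresis]\label{lem:hysteresis}
If $1\le t\le R-2$, and phases $t$ and $t+1$ have the same source $c$, then
\[
F_{t+1}(a_{t-1})-F_t(a_{t+1})\ge\tfrac14 .
\]
\end{lemma}
\begin{proof}
Every curve $G$ with $F_t\le G\le F_{t+1}$ maps $[a_{t-1},a_{t+1}]$ into $I=[F_t(a_{t+1}),F_{t+1}(a_{t-1})]$. It suffices to find two points of $I$ at distance at least $1/4$.

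The vector of phase $t$ has an entry $\alpha\in(a_{t-1},a_t]$, at some position $h\ge2$. The vector of phase $t+1$ has an entry $\alpha'\in(a_t,a_{t+1}]$, at some position $h'\ge2$. Both entries exceed $|c|$, so \eqref{eq:band} gives
\[
F_t(\alpha)\in[h-\tfrac32,h-\tfrac54),\qquad F_{t+1}(\alpha')\in[h'-\tfrac32,h'-\tfrac54).
\]
If $h\ne h'$, these two values suffice. If $h=h'$, then $\nu_c(h)$ rose from $\alpha$ to $\alpha'$ after the refresh of phase $t$ and no later than that of phase $t+1$. Consider its first increase in this period, to a value $\alpha''\le\alpha'$. The curve $G$ used then lies between $F_t$ and $F_{t+1}$. By rule d), $G(\alpha)\ge h-5/4$ and $G(\alpha'')=h-3/2$.
\end{proof}

Call $t\in\{1,\dots,R-2\}$ \textit{good} if phases $t$ and $t+1$ have the same source $c$, and $a_{t-1}$ and $a_{t+1}$ have the same $c$-cell. Otherwise call $t$ \textit{bad}.

\paragraph{Good indices.}
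Let $t$ be good and put $\Gamma=F_{t+1}-F_t$. Lemma~\ref{lem:slow}, applied to the views of the two refreshes, gives $\Gamma(a_{t\pm1})\le2\Gamma(a_t)=2\rho_t$. By Lemma~\ref{lem:hysteresis},
\[
\tfrac14\le F_{t+1}(a_{t-1})-F_t(a_{t+1})
=\Gamma(a_{t-1})+\delta_t-\rho_t+\delta_{t+1}+\Gamma(a_{t+1})
\le\delta_t+\delta_{t+1}+3\rho_t .
\]
Sum over the good indices and use \eqref{eq:rise}. Edge $u$ has at most $20V_u+12X_u$ of them.

\paragraph{Bad indices.}
For $c\in S\setminus\{r\}$ with parent $w$, let $H_c$ be the largest distance from $w$ to a node of $S\cap T_c$. If $c$ has a sibling in $S$, as every source does, define
\[
M_c=\min\Big\{H_c,\ 8\max_{c'\in C_w\setminus\{c\}}H_{c'}\Big\}.
\]
Suppose that phase $t<R$ of edge $u$ has source $c$. Let $A$ be the view of $u$ when it sends upward message $i_t$. This view is admissible, and $u\in T(A)$ because $a_t<\infty$. Choose a tip $\xi\preceq u$. Outside $T_c$, the view $A$ agrees with the view of $w$ at a refresh, so $T(A)$ also has a tip below another member of $C_w$. Lemmas~\ref{lem:geometry} and~\ref{lem:balance} give
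\[
d(w,u)\le a_{t-1}-|c|+1<a_t-|c|+1\le d(w,\xi)\le M_c .
\]
Therefore the endpoints of the phases of $u$ with source $c$ occupy at most
\[
N(u,c)=2+q\log_2\frac{M_c}{d(w,u)}
\]
different $c$-cells. These phases are consecutive, and the $a_t$ increase. Each change of cell makes at most two indices bad, and the change to the next source makes one more bad. So edge $u$ has at most $2\sum_cN(u,c)$ bad indices, where $c$ ranges over its sources.

For fixed $c$, there is at most one relevant edge $u$ at each distance $b\le M_c$ from $w$. Using $M^M/M!\le e^M$ and $q\ge2$,
\[
\sum_uN(u,c)\le\sum_{b=1}^{M_c}\Big(2+q\log_2\frac{M_c}b\Big)\le(2+q\log_2e)M_c\le3qM_c .
\]
To sum over $c$, select at each internal node of $S$ a child with the largest $H_c$. From an unselected child $c$, following selected children gives a path of $H_c$ nodes. These paths are disjoint, so the values $H_c$ of unselected children sum to at most $|S|$. An unselected child has $M_c\le H_c$. A selected child has $M_c\le8H_{c'}$ for an unselected sibling $c'$. Hence $\sum_cM_c\le9|S|$, and all edges together have at most $54q|S|$ bad indices.

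Finally, $R_u$ is at most $2$ plus the number of good and bad indices of $u$, and $R_u=0$ outside $S$. Thus
\[
\sum_uR_u\le2|S|+54q|S|+20\sum_uV_u+12\sum_uX_u\le55q|S|+20\sum_uV_u+12kD,
\]
which proves Proposition~\ref{prop:rounding}.\qed

\begin{thebibliography}{DDKPU15}

\bibitem[BCGX11]{BCGX11}
P.~Brass, F.~Cabrera-Mora, A.~Gasparri, and J.~Xiao.
Multirobot tree and graph exploration.
\textit{IEEE Transactions on Robotics}, 27(4), 2011.

\bibitem[CM24a]{CM24}
R.~Cosson and L.~Massouli\'e.
Collective tree exploration via potential function method.
In \textit{ITCS}, 2024.

\bibitem[CM24b]{CM24b}
R.~Cosson and L.~Massouli\'e.
Barely random algorithms and collective metrical task systems.
arXiv:2403.11267, 2024.

\bibitem[CM25]{CM25}
R.~Cosson and L.~Massouli\'e.
Asynchronous collective tree exploration: communication meets randomness.
arXiv:2507.15658, first version 2025.

\bibitem[CM26]{CM26}
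R.~Cosson and L.~Massouli\'e.
Polylogarithmic collective tree exploration.
arXiv:2609.26789, 2026.

\bibitem[CMV23]{CMV23}
R.~Cosson, L.~Massouli\'e, and L.~Viennot.
Breadth-first depth-next: optimal collaborative exploration of trees with low diameter.
arXiv:2301.13307, 2023.

\bibitem[Cos24]{Cos24}
R.~Cosson.
Breaking the $k/\log k$ barrier in collective tree exploration via tree-mining.
In \textit{SODA}, 2024.

\bibitem[CT26]{CT26}
C.~Coester and A.~Tudose.
Chasing small sets optimally against adaptive adversaries.
arXiv:2605.10927, 2026.

\bibitem[DDKPU15]{DDKPU15}
D.~Dereniowski, Y.~Disser, A.~Kosowski, D.~Paj\k{a}k, and P.~Uzna\'nski.
Fast collaborative graph exploration.
\textit{Information and Computation}, 243, 2015.

\bibitem[D\L S07]{DLS07}
M.~Dynia, J.~\L opusza\'nski, and C.~Schindelhauer.
Why robots need maps.
In \textit{SIROCCO}, 2007.

\bibitem[FGKP06]{FGKP06}
P.~Fraigniaud, L.~G\k{a}sieniec, D.~R. Kowalski, and A.~Pelc.
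Collective tree exploration.
\textit{Networks}, 48(3), 2006. Preliminary version in \textit{LATIN}, 2004.

\bibitem[HKLT14]{HKLT14}
Y.~Higashikawa, N.~Katoh, S.~Langerman, and S.~Tanigawa.
Online graph exploration algorithms for cycles and trees by multiple searchers.
\textit{Journal of Combinatorial Optimization}, 28(2), 2014.

\bibitem[HW90]{HW90}
M.~Herlihy and J.~Wing.
Linearizability: a correctness condition for concurrent objects.
\textit{ACM Transactions on Programming Languages and Systems}, 12(3), 1990.

\bibitem[Kor93]{Kor93}
R.~E. Korf.
Linear-space best-first search.
\textit{Artificial Intelligence}, 62(1), 1993.

\bibitem[Lam78]{Lam78}
L.~Lamport.
Time, clocks, and the ordering of events in a distributed system.
\textit{Communications of the ACM}, 21(7), 1978.

\end{thebibliography}

\end{document}
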